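\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,natbib,enumitem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\QED}{\hfill\emph{Q.E.D.}}

\begin{document}
\title{\normalsize\bf A SKETCHING APPROACH TO DISTINCT DISTANCES\\ IN HIGH-DIMENSIONAL NORMED SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many points can a $d$-dimensional normed space hold if only $k$ distances occur among them? Swanepoel conjectured in 1999 that the answer is at most $(k+1)^d$. He proved the bound $2^{kd}$, which has remained the best available unless $k$ is exponentially large in $d$. We lower it to $2^{k^{o(1)}d}$ for every norm, where the $o(1)$ depends on $k$ alone. The proof replaces the point set by a few \emph{sketches}, each of which magnifies many scales at once without adding dimensions. This falls short of the conjecture. For the $\ell_p$ norms with $1\le p\le2$, a second kind of sketch gives the bound $d^{(1+o(1))k}$, uniformly in $k$. This settles the leading order of the distinct distances problem for these norms in high dimension: the least number of distances among $n$ points is $(1+o(1))\log n/\log d$ whenever $d^{\omega(1)}\le n\le\exp(d^{o(1)})$.
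\end{abstract}

\section{Introduction}

A large set of points cannot have few distances, and \citet{erdos} asked for a precise form of this statement. Call a finite set a \emph{$k$-distance set} if at most $k$ non-zero distances occur between its points. In $d$-dimensional Euclidean space, such a set has at most $\binom{d+k}{k}$ points \citep{bbs,blokhuis}. The proof depends on the squared distance being a polynomial. Most norms have no such structure, and much less is known about them.

For an arbitrary norm, \citet{petty} shows that a one-distance set has at most $2^d$ points. \citet{swanepoel99} conjectures that a $k$-distance set has at most $(k+1)^d$ points, the size of the grid $\{0,\ldots,k\}^d$ in the maximum norm. He proves this in the plane and for the maximum norm. In general he obtains $2^{kd}$, along with a bound of the form $k^{\exp(O(d))}$ that is improved in \citet{polyanskii}. Bounds of the second kind beat the first only when $k$ is exponential in $d$. A survey is given in \citet[Section 8]{swanepoel18}. Thus, per dimension, the conjecture allows a factor of $k+1$ while the known estimate allows $2^k$.

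The difficulty is that the distances may be of very different sizes. If the largest is at most $\Delta$ times the smallest, a comparison of volumes gives at most $(1+2\Delta)^d$ points. But $k$ distances can occupy $k$ widely separated scales, and comparing volumes separately at each scale gives an exponent linear in $k$.

Our first contribution is a way to treat many scales with one comparison of volumes. We add up the displacements of a point within its clusters, each magnified to a common size, and call the sum a \emph{sketch} of the point. The summands could cancel, but convexity of the norm allows this only when the list of distances contains two nearly equal entries. We then show that the distances can be eliminated in an order that needs only $k^{o(1)}$ rounds of sketching. The factor per dimension drops from $2^k$ to $2^{k^{o(1)}}$. We do not prove Swanepoel's conjecture, nor the weaker bound $k^{O(d)}$. These results are in Sections 2 and 3.

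Our second contribution concerns $\ell_p^d$, the space $\mathbb R^d$ with the $\ell_p$ norm. For $k=1$ and $1\le p<2$, the bound $O_p(d\log d)$ is due to \citet{alon-pudlak} when $p=1$ and to \citet{ge-xu-zhou} otherwise. Building on \citet{smyth}, \citet{cgtx} obtain a bound that is polynomial in $d$ provided that $k<2p$. These results do not allow $k$ to grow, and for the $\ell_1$ norm they stop at $k=1$. In Section 4 we prove a bound for $1\le p\le2$ that holds for all $k$ and $d$. Its exponent is asymptotically exact whenever $k=d^{o(1)}$.

\subsection{Motivating Examples}

Let $\varepsilon$ be small, and take four points in the plane with the maximum norm,
\[
X_1=\{(0,0),\ (0,\varepsilon),\ (1,0),\ (1,\varepsilon)\}.
\]
The distances are $\varepsilon$ and $1$, so the volume bound is of order $\varepsilon^{-2}$. The points form two close pairs. Write $c(x)$ for the first point of the pair containing $x$, and magnify the pairs by the map
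\[
x\mapsto x+\frac{x-c(x)}{\varepsilon}.
\]
The images are $(0,0)$, $(0,1+\varepsilon)$, $(1,0)$ and $(1,1+\varepsilon)$. They are bounded and well separated, so volumes now give a bound that does not involve $\varepsilon$.

Next take $X_2=\{0,\varepsilon,1,1+\varepsilon\}$ on the line. The same map produces $0$, $1+\varepsilon$, $1$ and $2+\varepsilon$, and the two middle points nearly collide. They were at distance $1-\varepsilon$. Magnification pushed the point $\varepsilon$ towards $1$ because its partner $0$ is slightly farther from $1$ than it is. The failure can therefore be foreseen from the list of distances, which contains both $1-\varepsilon$ and $1$. We will see that this is the only way in which magnification fails, whatever the norm and however many scales are involved.

\section{Multiscale Sketching}

In this section and the next, $V$ is a real normed space of dimension $d$, and $k\ge2$. Logarithms are natural unless a base is shown. The letters $C$ and $c$ denote positive absolute constants. We use the standard fact that a ball of radius $R$ in $V$ can be covered by at most $(1+2R/r)^d$ closed balls of radius $r$. Put
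\[
\Lambda=4k,\qquad \lambda(a)=\lceil\log_\Lambda a\rceil ,
\]
and call $\lambda(a)$ the \emph{level} of the positive number $a$. Thus $\Lambda^{\lambda(a)-1}<a\le\Lambda^{\lambda(a)}$.

\subsection{Clusters}

The \emph{$\rho$-clusters} of a finite set are the connected components of the graph that joins two points when their distance is at most $\rho$. \citet{swanepoel99} uses such clusters when two consecutive distances differ by a factor of more than two. We need them at every scale.

\begin{lemma}\label{lem:cluster}
Every $\rho$-cluster of a $k$-distance set has diameter at most $k\rho$.
\end{lemma}
To see this, follow a path in the graph from a point $x$, and record the largest distance from $x$ reached so far. The record starts at zero, rises at most $k$ times, and rises by at most $\rho$ each time.

\subsection{What a Sketch Preserves}

Let $Y\subset V$ be a $k$-distance set, and let $S$ be a set of at most $k$ integers. For each $i\in S$, choose one point in every $\Lambda^i$-cluster of $Y$, and write $c_i(x)$ for the point chosen in the cluster of $x$. The sketch of $x\in Y$ is
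\begin{equation}\label{eq:sketch}
\widetilde x=\sum_{i\in S}\frac{x-c_i(x)}{\Lambda^{i}} .
\end{equation}
Sums of rescaled local maps go back to \citet{assouad}. Here all the summands lie in the original space $V$, and by Lemma~\ref{lem:cluster} each has norm at most $k$. Hence $\|\widetilde x\|\le k^2$, however widely the scales are spread.

\begin{definition}\label{def:resolve}
Let $A'$ be a set of positive numbers and let $a\in A'$. A number $a'\in A'$ \emph{obstructs} $a$ at the integer $i$ if
\begin{equation}\label{eq:obstruct}
\Lambda^{i-2}<a'-a\le k\Lambda^{i}.
\end{equation}
The set $S$ \emph{resolves} $a$ within $A'$ if $\lambda(a)\in S$ and no element of $A'$ obstructs $a$ at any $i\in S$ with $i<\lambda(a)$.
\end{definition}

\begin{lemma}\label{lem:sketch}
Suppose that the non-zero distances of $Y\subset V$ belong to a set $A'$ with $|A'|\le k$, and let $|S|\le k$. Then $Y$ can be partitioned into at most $(33k^3)^d$ cells so that no distance resolved by $S$ within $A'$ occurs inside a cell.
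\end{lemma}

\paragraph{Proof.}
Let $x,y\in Y$ be at a resolved distance $a$. Choose a linear functional $\phi$ of norm one with $\phi(x-y)=a$. We bound the contribution of each $i\in S$ to $\phi(\widetilde x-\widetilde y)$.

If $i\ge\lambda(a)$, then $a\le\Lambda^i$ and so $c_i(x)=c_i(y)$. The contribution is $a\Lambda^{-i}$. It is positive, and it exceeds $1/\Lambda$ for $i=\lambda(a)$.

If $i<\lambda(a)$, put $a'=\|c_i(x)-y\|$, which belongs to $A'\cup\{0\}$. Lemma~\ref{lem:cluster} gives $a'-a\le\|c_i(x)-x\|\le k\Lambda^i$. Since $a$ is not obstructed at $i$, it follows that $a'-a\le\Lambda^{i-2}$. Therefore
\[
\phi\big(x-c_i(x)\big)=a-\phi\big(c_i(x)-y\big)\ge a-a'\ge-\Lambda^{i-2}.
\]
The same argument with $\|x-c_i(y)\|$ in place of $a'$ gives $\phi(c_i(y)-y)\ge-\Lambda^{i-2}$. The contribution of $i$ is thus at least $-2\Lambda^{-2}$. Summing over $S$,
\[
\|\widetilde x-\widetilde y\|\ge\phi(\widetilde x-\widetilde y)>\frac1\Lambda-\frac{2k}{\Lambda^2}=\frac1{8k}.
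\]
Now cover the ball of radius $k^2$ by at most $(1+32k^3)^d$ balls of radius $1/(16k)$, and assign each point of $Y$ to one ball that contains its sketch. The points $x$ and $y$ are assigned to different balls. \QED

\medskip
Whether $S$ resolves $a$ depends only on the numbers in $A'$. The norm and the positions of the points play no further part. When the distances are not too close to each other, three sketches already give a bound of the conjectured shape.

\begin{corollary}\label{cor:lacunary}
Let $X\subset V$ be a $k$-distance set in which any two distances $a<a'$ satisfy $a'\ge(1+1/k)a$. Then $|X|\le(33k^3)^{3d}$.
\end{corollary}
Indeed, $a'-a>\Lambda^{\lambda(a)-1}/k>k\Lambda^i$ for all $i\le\lambda(a)-3$. Split the levels of the distances into residue classes modulo three. Every distance is resolved by its own class, so the common refinement of the three partitions consists of single points.

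\section{Results for Arbitrary Norms}

Let $A$ be the set of non-zero distances of a $k$-distance set $X\subset V$. In general, an element of $A$ may be obstructed at every level below its own. However, an obstruction disappears once the distance that causes it has been eliminated. We therefore apply Lemma~\ref{lem:sketch} in rounds, computing new sketches inside the cells of the previous round.

\subsection{The Order of Elimination}

It is convenient to keep distances of different levels apart.

\paragraph{Assumption N:} If $a,a'\in A$ and $\lambda(a)<\lambda(a')$, then $a'-a>\Lambda^{\lambda(a)-1}$.

\medskip\noindent
This is only a normalization. The numbers $\log_\Lambda a$, taken modulo one, miss some open arc of length $1/k$. After rescaling $X$, we may take this arc to be $(0,1/k)$. If $a\le\Lambda^j<a'$, then $a'\ge\Lambda^{j+1/k}>\Lambda^j(1+1/k)$, and Assumption N follows.

\begin{proposition}\label{prop:order}
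Let $A$ be a set of at most $k$ positive numbers that satisfies Assumption N. Let $h\ge2$ and $q\ge1$ be integers with $h^q\ge k$, and put $L=\lceil\log_2k\rceil$. Then there are a partition $A=Q_1\cup\cdots\cup Q_R$ and sets $S_1,\ldots,S_R\subset\lambda(A)$ such that
\begin{itemize}[itemsep=0mm]
\item[(i)] $S_r$ resolves every element of $Q_r$ within $Q_r\cup\cdots\cup Q_R$;
\item[(ii)] $R\le C\,h(\log k)^2\,(L+1)^q$.
\end{itemize}
\end{proposition}
The proof is in Appendix A. The idea is to arrange the distances of each level in a tree according to how close they are to one another. Obstructions to $a$ come from branches that leave the path from the root to $a$. At most $h\log k$ of the branchings remove more than a $1/h$ share of the leaves, and a random choice of scales avoids these. The other branchings can be numerous. But if small branches near the root are eliminated first, those that remain fall into $q$ dyadic ranges of scales. All $q$ ranges are avoided by fixing at most $q$ binary digits.

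\subsection{The Size of a $k$-Distance Set}

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that for all $k\ge3$, all $d\ge1$ and every $d$-dimensional real normed space, every $k$-distance set $X$ satisfies
\[
\log|X|\le d\,\exp\Big(C\sqrt{\log k\,\log\log k}\Big).
\]
\end{theorem}

\paragraph{Proof.}
Rescale so that Assumption N holds, and take $Q_r$ and $S_r$ from Proposition~\ref{prop:order}. Start with the single cell $X$. Suppose that before round $r$, all non-zero distances inside cells belong to $A'=Q_r\cup\cdots\cup Q_R$. Apply Lemma~\ref{lem:sketch} to each cell with this $A'$ and with $S=S_r$. The number of cells grows by a factor of at most $(33k^3)^d$, and no distance in $Q_r$ occurs inside a new cell. After round $R$ the cells are single points. Hence
\[
\log|X|\le Rd\log(33k^3)\le C\,d(\log k)^3\underbrace{h}_{\text{large branches}}\ \underbrace{(L+1)^q}_{\text{small branches}}.
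\]
To balance the last two factors, put $\eta=\sqrt{\log k\,\log(L+1)}$ and choose
\[
q=\Big\lceil\sqrt{\log k/\log(L+1)}\,\Big\rceil,\qquad h=\lceil k^{1/q}\rceil .
\]
Then $h\le2e^{\eta}$ and $(L+1)^q\le(L+1)e^{\eta}$. Thus $\log|X|\le Cd(\log k)^4e^{2\eta}$, which gives the theorem. \QED

\medskip
The bound is smaller than $2^{kd}$ in every dimension once $k$ exceeds an absolute constant. It is also smaller than the bounds with exponent exponential in $d$, up to $k=\exp(cd^2/\log d)$. Solving for $k$ gives the following form of the result.

\begin{corollary}\label{cor:general}
Let $\tau=(\log n)/d$ exceed a suitable absolute constant. Any $n$ points in any $d$-dimensional normed space determine at least $\tau^{\,c\log\tau/\log\log\tau}$ distinct distances.
\end{corollary}
The bound $2^{kd}$ gives only $\tau/\log2$ distances. Corollary~\ref{cor:general} gives more than any fixed power of $\tau$, while the conjecture predicts $e^\tau-1$.

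\section{Refinements for the $\ell_p$ Norms}

A bound valid for all norms must be exponential in $d$, as the cube shows. For $\ell_p^d$ with $1\le p\le2$ we can count dimensions instead of volumes. \citet{lrs} treat the Euclidean case by multiplying one factor for each distance, which produces an identity matrix. \citet{smyth}, \citet{alon-pudlak} and \citet{cgtx} approximate such factors by matrices of low rank. To let $k$ grow, we use approximations at all accuracies together, and we keep a product only when the total accuracy of its factors is low. This is the truncation rule of \citet{smolyak}.

\subsection{Sketching by Rounding}

Put $D=2d(\lceil\log_2d\rceil+1)$. Rounding each coordinate to a given number of significant digits produces a sketch of small rank.

\begin{lemma}\label{lem:round}
Let $1\le p\le2$. There are a map $f$ from the unit ball of $\ell_p^d$ to a Hilbert space and subspaces $W_0\subset W_1\subset\cdots$ such that, for all $x,y$ in the ball and all $\ell\ge0$,
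\begin{itemize}[itemsep=0mm]
\item[(i)] $f(0)=0$ and $\|f(x)-f(y)\|^2=\|x-y\|_p^p$;
\item[(ii)] $\dim W_\ell\le2^\ell D$ and $\mathrm{dist}(f(x),W_\ell)^2\le2^{1-\ell}$.
\end{itemize}
\end{lemma}

\begin{proposition}\label{prop:window}
Let $1\le p\le2$. Suppose that $Y\subset\ell_p^d$ is an $s$-distance set whose largest distance is at most $\Delta$ times its smallest, where $\Delta\ge1$. Then $|Y|\le(23^3D\Delta^4)^s$.
\end{proposition}
Both statements are proved in Appendix B. The cost of each distance in Proposition~\ref{prop:window} does not depend on $s$, but it does depend on $\Delta$. We remove this dependence by cutting the range of distances into windows.

\subsection{The Choice of Windows}

\begin{theorem}\label{thm:lp}
There is an absolute constant $C$ such that for all $1\le p\le2$ and all $k,d\ge1$, every $k$-distance set $X\subset\ell_p^d$ satisfies
\[
|X|\le\Big(d\,e^{C\sqrt{\log(2d)}}\Big)^k .
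\]
\end{theorem}

\paragraph{Proof.}
Let $w\ge1$ be an integer and put $r_j=2^{t+wj}$ for $j\in\mathbb Z$. By averaging, we can choose $t\in\{0,\ldots,w-1\}$ so that the intervals $(r_j,2r_j]$ contain at most $k/w$ of the distances of $X$ in total. Let $s_j$ be the number of distances in the window $(r_j,2r_{j+1}]$. Then $\sum_js_j\le k(1+1/w)$.

Suppose that $Y\subset X$ has diameter at most $2r_{j+1}$. Let $Z$ be a maximal subset of $Y$ whose points are more than $r_j$ apart. Its distances lie in the $j$-th window, so Proposition~\ref{prop:window} applies to $Z$ with $s=s_j$ and $\Delta=2^{w+1}$. By maximality, $Y$ is a union of $|Z|$ sets of diameter at most $2r_j$. Start with $Y=X$ and a large $j$, and repeat with decreasing $j$ until $2r_j$ is below the smallest distance. This gives
\[
\log|X|\le k\Big(1+\frac1w\Big)\log\big(23^3D\,2^{4w+4}\big).
\]
Since $\log D\le\log d+C\sqrt{\log(2d)}$, the choice $w=\lceil\sqrt{\log(2d)}\,\rceil$ proves the theorem. \QED

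\medskip
For a lower bound, take the zero-one vectors with exactly $k$ ones, where $k\le d$. Their distances are among $(2j)^{1/p}$ for $1\le j\le k$, and there are $\binom dk\ge(d/k)^k$ of them. The largest $k$-distance set therefore has $d^{(1+o(1))k}$ points whenever $k=d^{o(1)}$. For $p=1$ the factor $e^{C\sqrt{\log(2d)}}$ cannot be replaced by a constant.\footnote{The preprint \emph{Kusner's conjecture is false for $p=1$: Equilateral sets beyond every linear bound} (arXiv:2612.20038) constructs one-distance sets in $\ell_1^d$ with at least $cd\sqrt{\log\log d}$ points for infinitely many $d$.}

\begin{corollary}\label{cor:lp}
Let $1\le p\le2$.
\begin{itemize}[itemsep=0mm]
\item[(i)] Suppose that $d\to\infty$, $\log n/\log d\to\infty$ and $\log\log n=o(\log d)$. Then the least number of distinct distances among $n$ points of $\ell_p^d$ is $(1+o(1))\log n/\log d$.
\item[(ii)] For each $\varepsilon\in(0,1)$ and all sufficiently large $d$, the conjectured bound $(k+1)^d$ holds in $\ell_p^d$ for every $k\le(1-\varepsilon)d$.
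\end{itemize}
\end{corollary}
In part (i), the lower bound is Theorem~\ref{thm:lp}. For the upper bound, fix $\varepsilon>0$ and let $k=\lceil(1+\varepsilon)\log n/\log d\rceil$. Then $k=d^{o(1)}$, so eventually $(d/k)^k\ge n$. For part (ii), we need $k/\log(k+1)\le d/(\log d+C\sqrt{\log(2d)})$. The left side increases with $k$, and the inequality holds at $k=(1-\varepsilon)d$ when $d$ is large.

\section{Concluding Remarks}

We have studied sets with few distances when the dimension is large and the number of distances may grow with it. There are three conclusions.
\begin{enumerate}[itemsep=0mm]
\item In every norm, a $k$-distance set has at most $2^{k^{o(1)}d}$ points.
\item If distinct distances differ by a factor of at least $1+1/k$, the bound is $k^{O(d)}$, however widely they are spread.
\item In $\ell_p^d$ with $1\le p\le2$, the bound is $d^{(1+o(1))k}$ for all $k$, and the exponent is sharp for $k=d^{o(1)}$.
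\end{enumerate}

Swanepoel's conjecture remains open. One sketch costs only $k^{O(d)}$, so the gap between Theorem~\ref{thm:general} and a bound of that form lies entirely in the number of rounds. The rounds are needed only when distances agree to many digits, and a better treatment of such distances is the natural next step. Theorem~\ref{thm:lp} also leaves out $p>2$, where the Hilbert space representation in Lemma~\ref{lem:round} is not available.

\appendix
\section*{Appendices}

\section{Proof of Proposition \ref{prop:order}}

The separation of large from small branches is in the spirit of \citet{sleator-tarjan}. Labeling a pair of integers by a digit in which they differ is a device familiar from \citet{cole-vishkin}.

We treat the four residue classes of levels modulo $4$ one after another. Fix a class, and list the elements of $\lambda(A)$ in it as $i_0<i_1<\cdots<i_{m-1}$. Then $m\le k$ and $i_{v-1}\le i_v-4$. We call $0,\ldots,m-1$ \emph{positions}. Below, $a$ is an element of $A$ whose level lies in this class, and $u$ is the position with $\lambda(a)=i_u$.

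\paragraph{Blocks.}
For $0\le v<u$, let $B_v(a)$ be the $\Lambda^{i_v+1}$-cluster of $a$ in the subset $\{a'\in A:\lambda(a')=i_u\}$ of the real line. Put $B_{-1}(a)=\{a\}$. These blocks increase with $v$. If $a'\in B_v(a)$, then $B_{v'}(a')=B_{v'}(a)$ for $v\le v'<u$. We claim that
\begin{equation}\label{eq:branch}
\text{if $a'\in A$ obstructs $a$ at $i_v$ with $v<u$, then } a'\in B_v(a)\setminus B_{v-1}(a).
\end{equation}
By (\ref{eq:obstruct}), $0<a'-a\le k\Lambda^{i_v}\le\Lambda^{i_v+1}<\Lambda^{i_u-1}$. Assumption N then forces $\lambda(a')=i_u$, and so $a'\in B_v(a)$. If $v=0$, the claim follows from $a'\ne a$. If $v\ge1$, the block $B_{v-1}(a)$ has at most $k$ elements, so its diameter is at most
\[
k\Lambda^{i_{v-1}+1}\le k\Lambda^{i_v-3}\le\Lambda^{i_v-2}<a'-a .
\]
This proves (\ref{eq:branch}).

\paragraph{Large branches.}
Call a position $v<u$ \emph{heavy} for $a$ if
\[
|B_{v-1}(a)|<(1-1/h)\,|B_v(a)| .
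\]
At each heavy position the size of the block grows by a factor of more than $e^{1/h}$. The sizes lie between $1$ and $k$, so $a$ has at most $z=\lceil h\log k\rceil$ heavy positions.

Say that a set $T$ of positions \emph{suits} $a$ if it contains $u$ and contains no position that is heavy for $a$. Form $T$ by including each position independently with probability $1/(z+1)$. It suits a given $a$ with probability at least
\[
\frac1{z+1}\Big(1-\frac1{z+1}\Big)^z\ge\frac1{e(z+1)} .
\]
Draw $N=\lfloor e(z+1)\log k\rfloor+1$ such sets independently. The probability that some $a$ is suited by none of them is at most $k\exp(-N/(e(z+1)))<1$. We may therefore fix $T_1,\ldots,T_N$ and, for every $a$, an index $t(a)$ such that $T_{t(a)}$ suits $a$. Note that $N\le Ch(\log k)^2$.

\paragraph{Small branches.}
Write positions with $L$ binary digits, numbered $1,\ldots,L$ starting from the least significant. For $v<u$, let $\beta(v,u)$ be the number of the most significant digit in which $v$ and $u$ differ, and put $\beta(u,u)=0$. Two facts will be used:
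\begin{itemize}[itemsep=0mm]
\item[(a)] if $v<u$, then digit $\beta(v,u)$ equals $1$ in $u$ and equals $0$ in $v$;
\item[(b)] if $v\le v'\le u$, then $\beta(v,u)\ge\beta(v',u)$.
\end{itemize}
For $s=1,\ldots,q$, let $e_s(a)$ be the least position $v<u$ with $|B_v(a)|>h^{q-s}$. If there is none, put $e_s(a)=u$. The \emph{signature} of $a$ is
\[
\sigma(a)=(\sigma_1(a),\ldots,\sigma_q(a))\in\{0,\ldots,L\}^q,\qquad \sigma_s(a)=\beta(e_s(a),u).
\]
Signatures are ordered lexicographically.

\begin{lemma}\label{lem:signature}
Let $0\le v<u$, and let $a'\in B_v(a)\setminus B_{v-1}(a)$ satisfy $\sigma(a')\ge\sigma(a)$. Then either $v$ is heavy for $a$, or $\beta(v,u)=\sigma_s(a)$ for some $s$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:signature}.}
Since $2\le|B_v(a)|\le k\le h^q$, there is an $s\in\{1,\ldots,q\}$ with
\[
h^{q-s}<|B_v(a)|\le h^{q-s+1}.
\]
The numbers $a$ and $a'$ have the same level, and they have the same blocks at all positions from $v$ on. For $s'<s$, none of their blocks at positions up to $v$ has more than $h^{q-s'}$ elements. Hence $e_{s'}(a)=e_{s'}(a')$, and the two signatures agree before entry $s$. It follows that $\sigma_s(a')\ge\sigma_s(a)$. Also $e_s(a)\le v$, so (b) gives
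\begin{equation}\label{eq:sandwich}
\sigma_s(a')\ge\sigma_s(a)\ge\beta(v,u).
\end{equation}
If $|B_{v-1}(a')|\le h^{q-s}$, then $e_s(a')=v$. In that case $\sigma_s(a')=\beta(v,u)$, and equality holds throughout (\ref{eq:sandwich}). Otherwise $B_{v-1}(a')$ is a subset of $B_v(a)$ that is disjoint from $B_{v-1}(a)$ and has more than $h^{q-s}\ge|B_v(a)|/h$ elements. Then $v$ is heavy for $a$. \QED

\medskip
We can now finish the proof of the proposition. Label each $a\in A$ by the triple consisting of the residue of $\lambda(a)$, the signature $\sigma(a)$, and the index $t(a)$. Let $Q_1,\ldots,Q_R$ be the classes of equal labels, in lexicographic order. Then $R\le4N(L+1)^q$, which is (ii).

Let $Q_r$ have signature $\sigma$ and index $t$. Using the positions of its residue class, define
\[
S_r=\big\{i_v:\ v\in T_t,\ \text{and digit $\sigma_s$ of $v$ equals $1$ for every $s$ with $\sigma_s\ne0$}\big\}.
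\]
Take $a\in Q_r$, with $\lambda(a)=i_u$. Since $T_t$ suits $a$, fact (a) shows that $i_u\in S_r$. Suppose that some $a'\in Q_r\cup\cdots\cup Q_R$ obstructs $a$ at $i_v$ with $v<u$. By (\ref{eq:branch}), $a'\in B_v(a)\setminus B_{v-1}(a)$. In particular $a'$ has the same level as $a$, so the order of the classes gives $\sigma(a')\ge\sigma(a)$. Lemma~\ref{lem:signature} leaves two cases. If $v$ is heavy for $a$, then $v\notin T_t$. If $\beta(v,u)=\sigma_s$, then $\sigma_s\ne0$ and, by (a), digit $\sigma_s$ of $v$ equals $0$. In both cases $i_v\notin S_r$. Thus $S_r$ resolves $a$, which is (i). \QED

\section{Proofs for Section 4}

\paragraph{Proof of Lemma \ref{lem:round}.}
By \citet{schoenberg}, for $0<p\le2$ there is a map $\Phi$ from $\mathbb R$ to a Hilbert space $H$ with $\Phi(0)=0$ and $\|\Phi(t)-\Phi(t')\|^2=|t-t'|^p$. Define $f(x)=(\Phi(x_1),\ldots,\Phi(x_d))\in H^d$. Then (i) holds.

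Let $b=\lceil\log_2d\rceil$. Cut $[0,1]$ into the interval $[0,2^{-b}]$ and the intervals $[2^{-i},2^{1-i}]$ for $1\le i\le b$. Divide each of these into $2^\ell$ equal parts, and let $\Gamma_\ell$ consist of all the endpoints and their negatives. The sets $\Gamma_\ell$ are nested, and $\Gamma_\ell$ has $2(b+1)2^\ell$ non-zero elements. Let $W_\ell$ be the direct sum of $d$ copies of the span of $\Phi(\Gamma_\ell)$. Its dimension is at most $2^\ell D$. Every $t\in[-1,1]$ is within $2^{-\ell}\max(|t|,1/d)$ of $\Gamma_\ell$. Rounding each coordinate of $x$ to $\Gamma_\ell$ therefore gives
\[
\mathrm{dist}(f(x),W_\ell)^2\le2^{-\ell p}\sum_{j=1}^d\max(|x_j|,1/d)^p\le2^{-\ell}\big(1+d^{1-p}\big)\le2^{1-\ell},
\]
which is (ii). \QED

\paragraph{Proof of Proposition \ref{prop:window}.}
Let $n=|Y|$. We may assume that $n\ge2$, that $Y$ has exactly $s$ distances, that its diameter is one, and that $0\in Y$. Then $Y$ lies in the unit ball, and every distance $a$ satisfies $1\le a^{-p}\le\Delta^2$. For each distance $a$, define the $n\times n$ matrix
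\[
M_a(x,y)=1-a^{-p}\|x-y\|_p^p,\qquad x,y\in Y.
\]
The entrywise product of these $s$ matrices is the identity $I_n$.

Call a matrix an \emph{$(r,\gamma)$-piece} if it equals $FG^T$, where $F$ and $G$ are $n\times r$ matrices whose rows have Euclidean norm at most $\sqrt\gamma$. Taking tensor products of rows shows that the entrywise product of an $(r,\gamma)$-piece and an $(r',\gamma')$-piece is an $(rr',\gamma\gamma')$-piece.

Let $P_\ell$ be the orthogonal projection onto $W_\ell\cap W_{\ell-1}^\perp$, with $W_{-1}=\{0\}$. By Lemma~\ref{lem:round}, $f(x)=\sum_{\ell\ge0}P_\ell f(x)$, $\|f(x)\|\le1$, and $\|P_\ell f(x)\|^2\le2^{2-\ell}$. Hence
\[
M_a(x,y)=1-a^{-p}\|f(x)\|^2-a^{-p}\|f(y)\|^2+\sum_{\ell\ge0}2a^{-p}\big\langle P_\ell f(x),P_\ell f(y)\big\rangle .
\]
The first three terms are $(1,\Delta^2)$-pieces. The $\ell$-th term of the series is a $(2^\ell D,\,8\Delta^22^{-\ell})$-piece. The sum of $r^{1/3}\gamma^{2/3}$ over all these pieces is
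\[
\Delta^{4/3}\Big(3+4D^{1/3}\sum_{\ell\ge0}2^{-\ell/3}\Big)\le23\,D^{1/3}\Delta^{4/3}.
\]
Multiplying out the $s$ expansions, we obtain an absolutely convergent series $I_n=\sum_\alpha N_\alpha$ in which $N_\alpha$ is an $(r_\alpha,\gamma_\alpha)$-piece and
\begin{equation}\label{eq:pieces}
\sum_\alpha r_\alpha^{1/3}\gamma_\alpha^{2/3}\le\big(23\,D^{1/3}\Delta^{4/3}\big)^s .
\end{equation}

Call $\alpha$ \emph{kept} if $r_\alpha\le\gamma_\alpha n$. Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto the orthogonal complement of the span of the columns of all kept pieces. Then $\Pi N_\alpha=0$ for every kept $\alpha$. For any other piece $N_\alpha=FG^T$, the Cauchy--Schwarz inequality for the Frobenius norm gives $|\mathrm{tr}(\Pi N_\alpha)|\le\|F\|_F\|G\|_F\le\gamma_\alpha n$. Therefore
\[
n-\sum_{\alpha\text{ kept}}r_\alpha\le\mathrm{tr}(\Pi)=\sum_\alpha\mathrm{tr}(\Pi N_\alpha)\le\sum_{\alpha\text{ not kept}}\gamma_\alpha n .
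\]
Rearranging,
\[
n\le\sum_\alpha\min(r_\alpha,\gamma_\alpha n)\le n^{2/3}\sum_\alpha r_\alpha^{1/3}\gamma_\alpha^{2/3}.
\]
Together with (\ref{eq:pieces}), this gives $n\le(23^3D\Delta^4)^s$. \QED

\end{document}
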